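\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Uh}{\widehat U}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The permuted extended tube]
{A Runge property for the permuted extended tube and applications to Wightman functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the envelope of holomorphy of Wightman's permuted extended tube is single-sheeted, for any number of points and in every space-time dimension $d\ge2$. It is the union of the polynomial hulls of the compact subsets of the permuted extended tube. The proof rests on a convexity property of the complex distance, which bounds the analytic continuation of a radial kernel.
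\end{abstract}
\maketitle

\section{Introduction}

The $k$-point functions of a Wightman field theory are holomorphic on a domain which does not depend on the theory, the {\it permuted extended tube}. We recall it in Euclidean coordinates $\xi=(\xi_0,\xi')\in\C\times\C^{d-1}$. The future tube is $T=\{\Re\xi_0>|\Im\xi'|\}$, and the complex Lorentz group is the complexification $K_\C=SO(d,\C)$ of $K=SO(d)$. The $k!$ orderings of the fields give $k!$ tubes, with union
\begin{equation}\label{P}
P=\{x\in(\C^d)^k:\ x_i-x_j\in T\cup(-T)\ \text{ for all } i\ne j\}.
\end{equation}
The permuted extended tube is
\begin{equation}\label{U}
U=K_\C\cdot P
\end{equation}
(cf.\ \cite{HW, SW}). For $k\ge3$ it is not a domain of holomorphy. All holomorphic functions on $U$ continue to its envelope of holomorphy, a Stein manifold with a locally biholomorphic map
\begin{equation}\label{env}
\pi:\Uh\longrightarrow(\C^d)^k .
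\end{equation}

The study of $\Uh$ began with K\"all\'en and Wightman, who computed it for $k=3$ (cf.\ \cite{KW, R2}). For general $k$, Ruelle showed that it reaches all totally spacelike configurations \cite{R1}, and Tomozawa showed that Wightman functions are single-valued on $U$ itself \cite{T}. If only one ordering is used in (\ref{P}), then (\ref{U}) is already a domain of holomorphy. This is the extended future tube conjecture, proved by Zhou \cite{Z} for $d=4$ and by Heinzner and Sch\"utzdeller \cite{HS} in general. More recently, Kontsevich and Segal proved that $\Uh$ reaches all configurations of distinct points in a real subspace carrying an allowable complex metric \cite[Prop.\ 2.3]{KS}.

\smallskip
This article answers a basic question left open by these results: {\it is $\pi$ injective?} If it were not, an analytic continuation forced by the axioms could lead to two different values at one configuration. The question is recorded as open in \cite{KS}, and to our knowledge it has not been decided for any $k\ge4$. Notice that $U$ is not star-shaped with respect to any point, since $U=-U$ and $0\notin U$.

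One step of our method has a parallel in the paper \cite{KO} of Kr\"otz and Otto on the complex crown of a symmetric space. Their argument has three steps. A $K$-invariant function continues to a $K_\C$-invariant one, which in rank one is a function of a single elementary invariant $\Phi$. On the orbit of the real group through an imaginary point, $\Phi$ is confined to a convex region of the plane. Hence the continued function is bounded on such orbits as soon as it is bounded on that region. A similar pattern appears here for the Euclidean motion group, with $\Phi(\xi)=\xi_0^2+\dots+\xi_{d-1}^2$.

The function to be continued is a convolution kernel. Baouendi and Treves \cite{BT} obtain local polynomial approximation by convolving with a Gaussian along a totally real submanifold and then moving the submanifold. A Gaussian is of no use here, because the argument of $\Phi$ on $T$ comes arbitrarily close to $\pm\pi$. The convexity property shows that a radial kernel of Mittag-Leffler type can take its place, and the $K_\C$-invariance of this kernel carries the approximation from $P$ to all of $U$. The outcome is our main result.

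\medskip\noindent{\bf Theorem 5.2.} {\it Let $d\ge2$ and $k\ge2$. Then $\pi$ is injective, and the polynomials are dense in $\Oc(U)$. The domain $\Uh\subseteq(\C^d)^k$ is the union of the polynomial hulls of the compact subsets of $U$.}

\medskip
This characterizes $\Uh$ for all $k$, although it does not give equations for the boundary as in \cite{KW}. The proof also yields a formula which recovers a Wightman function on all of $\Uh$ from its Euclidean values (Theorem \ref{wick}). For invariant functions we obtain:

\medskip\noindent{\bf Theorem 6.2.} {\it Whether $x$ lies in $\Uh$ depends only on the numbers $\Phi(x_i-x_j)$. Every holomorphic function on $U$ which is invariant under translations and $O(d,\C)$ is a locally uniform limit of $k$-point functions of Wick polynomials in free fields.}

\medskip
In the last section we use analytic discs to show that $\Uh$ contains a conical neighborhood of the Euclidean configurations whose width does not depend on $k$.

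\section{Notation and basic facts}

Throughout, $d\ge2$, $k\ge2$ and $n=dk$. We write $|\cdot|$ for Hermitian norms, and $\Phi$ for the sum of the squares of the coordinates in any number of variables. Euclidean space is $E=\R^d$, and Minkowski space is $i\R\times\R^{d-1}$. The {\it chords} of $x\in(\C^d)^k$ are the vectors $x_i-x_j$, $i<j$. Put
\[
\ell(\xi)=|\Re\xi_0|-|\Im\xi'|,\qquad \Phi_{ij}(x)=\Phi(x_i-x_j),\qquad D=\prod_{i<j}\Phi_{ij}.
\]
The function $\ell$ is positively homogeneous and $2$-Lipschitz. A configuration lies in $P$ if and only if $\ell>0$ on all its chords. As $P$ is stable under $\xi_0\mapsto-\xi_0$, the set $U$ is stable under $O(d,\C)$. It is connected (cf.\ Remark \ref{conn}). The letters $c,C$ denote positive constants.

Spaces of holomorphic functions carry the topology of locally uniform convergence. We regard $U$ as an open subset of $\Uh$, and give $\Uh$ the metric and measure pulled back by $\pi$. Let $\widehat\delta(p)$ be the supremum of the radii $r$ such that $\pi$ maps a neighborhood of $p\in\Uh$ bijectively onto the ball of radius $r$ around $\pi(p)$. Set
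\[
\rho=\log(1+|\pi|^2)+\max(0,-\log\widehat\delta\,).
\]

\begin{lemma}\label{facts}
\begin{enumerate}
\item Restriction $\Oc(\Uh)\to\Oc(U)$ is an isomorphism of Fr\'echet spaces, and $\rho$ is continuous and plurisubharmonic.
\item Let $\varphi\not\equiv-\infty$ be plurisubharmonic on $\Uh$, and let $\omega$ be a smooth $\bar\partial$-closed $(0,1)$-form with $\int|\omega|^2e^{-\varphi}<\infty$. Then $\bar\partial u=\omega$ has a solution with
\[
\int_{\Uh}|u|^2e^{-\varphi}(1+|\pi|^2)^{-2}\le\int_{\Uh}|\omega|^2e^{-\varphi}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the open mapping theorem and the pseudoconvexity of envelopes \cite[\S5.4]{H}. Part (2) is H\"ormander's estimate \cite[Thm.\ 4.4.2]{H}, which holds on every Stein Riemann domain over $\C^n$ (cf.\ \cite[Ch.\ 2]{JP}).
\end{proof}

For $y\in P$ let $\delta(y)=\min(1,\dist(y,\partial P))$.

\begin{definition}
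A function $f\in\Oc(U)$ is {\it tempered of order} $m\in\mathbb N$ if for every compact $Q\subseteq K_\C$ there is a constant $C$ with
\[
|f(gy)|\le C(1+|y|)^m\,\delta(y)^{-m}\qquad(g\in Q,\ y\in P).
\]
\end{definition}

\begin{lemma}\label{L2}
If $f\in\Oc(\Uh)$ and $\int|f|^2e^{-\nu\rho}<\infty$ for some $\nu\in\mathbb N$, then $f|_U$ is tempered of order $n+\nu$.
\end{lemma}
\begin{proof}
There is $c\le1$, depending only on $Q$, such that for $r=c\,\delta(y)$ the ball of radius $2r$ around $gy$ lies in $gP\subseteq U$. On the concentric ball of radius $r$ we have $\widehat\delta\ge r$, and hence $e^\rho\le C(1+|y|)^2/r$. The mean value inequality gives $|f(gy)|^2\le Cr^{-2n-\nu}(1+|y|)^{2\nu}$.
\end{proof}

\section{The geometry of the permuted tubes}

In this section we pass a deformation of $E$ through a given configuration in $P$. We must ensure that all configurations on the deformed space stay in $U$, at a controlled distance from its boundary.

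For $L\ge1$ consider the closed cone
\[
S_L=\{\xi\in\C^d:\ |\Re\xi_0|+|\Im\xi_0|\le L\,\ell(\xi)\}.
\]
It contains $E$, it is symmetric, and its definition does not involve $\Re\xi'$. The half $S_L^+=S_L\cap\{\Re\xi_0\ge0\}$ is convex. For $\xi\in S_L$ we have
\begin{equation}\label{cone}
\ell(\xi)\ge|\Re\xi_0|/L,\qquad|\Im\xi|\le L|\Re\xi_0| .
\end{equation}
In particular, either $\ell(\xi)>0$ or $\xi\in E$.

Let $\Gamma_L$ be the set of configurations all of whose chords lie in $S_L\setminus\{0\}$. It contains all configurations of distinct points of $E$. Every compact subset of $P$ lies in some $\Gamma_L$. The next statement is a uniform version of the classical fact that $U$ contains the Euclidean configurations.

\begin{prop}\label{rot}
For each $L\ge1$ there is $c>0$ with the following property. For every $y\in\Gamma_L$ there exists $R\in K$ such that $Ry\in P$ and
\[
\dist(Ry,\partial P)\ge c\min_{i<j}|y_i-y_j| .
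\]
In particular $\Gamma_L\subseteq U$.
\end{prop}
\begin{proof}
Let $\Sigma$ be the set of unit vectors in $S_L$, and let $p=k(k-1)/2$. The function
\[
(\xi^1,\dots,\xi^p)\longmapsto\max_{R\in K}\ \min_q\ \ell(R\xi^q)
\]
is continuous on the compact set $\Sigma^p$. We claim that it is positive. If $\ell(\xi^q)>0$, then $\ell(R\xi^q)>0$ for all $R$ near the identity. Otherwise $\xi^q$ is real, and $\ell(R\xi^q)=|(R\xi^q)_0|$. Since $d\ge2$, the analytic function $R\mapsto(R\xi^q)_0$ is not identically zero on the connected group $K$, so its zero set is nowhere dense. Thus a generic $R$ near the identity works for all $q$.

Let $c_0>0$ be the minimum of this function. Applying the above to the normalized chords of $y$, we find $R$ with $\ell(R(y_i-y_j))\ge c_0|y_i-y_j|$ for all $i<j$. Moving a configuration by less than $r$ changes $\ell$ on each chord by less than $4r$. Hence $c=c_0/4$ has the required property.
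\end{proof}

\begin{remark}\label{conn}
The configurations of distinct points of $E$ form a connected subset of $U$ which meets each of the $k!$ convex components of $P$. As $K_\C$ is connected, so is $U$.
\end{remark}

We now construct the deformation. Totally real graphs through a configuration are also used in \cite{KS}.

\begin{prop}\label{graph}
Let $x\in P\cap\Gamma_L$, and let $V=\{\tau\in\C:\dist(\tau,[0,1])<1/(4L^2)\}$. There is a bounded, piecewise affine, $L$-Lipschitz map $\gamma:\R\to E$ such that the maps
\[
\iota_\tau:E\to\C^d,\qquad\iota_\tau(a)=a+i\tau\gamma(a_0),
\]
satisfy:
\begin{enumerate}
\item $\iota_1(\Re x_j)=x_j$ for all $j$;
\item $\iota_\tau(a)-\iota_\tau(b)\in S_{4L^2}\setminus\{0\}$ for all $a\ne b$ and all $\tau\in V$.
\end{enumerate}
\end{prop}
\begin{proof}
The numbers $s_j=\Re x_{j,0}$ are distinct. Put $\gamma(s_j)=\Im x_j$, let $\gamma$ be affine between consecutive $s_j$, and let it be constant on the two unbounded intervals. Then (1) holds. On each interval the vector $(1,0)+i\dot\gamma$ lies in $S_L^+$, so $|\dot\gamma|\le L$ by (\ref{cone}). By convexity, $(1,0)+it\dot\gamma\in S_L^+$ for $0\le t\le1$.

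Write $\xi(\tau)=\iota_\tau(a)-\iota_\tau(b)$. We may assume that $s=a_0-b_0\ge0$. If $s=0$, then $\xi(\tau)=a-b\in E\setminus\{0\}$.

Let $s>0$. Integration from $b_0$ to $a_0$ shows that $\xi(t)\in S_L^+$ and $\Re\xi_0(t)=s$ for $0\le t\le1$. If $|\tau-t|<1/(4L^2)$, then $|\xi(\tau)-\xi(t)|\le s/(4L)$. Therefore
\[
\ell(\xi(\tau))\ge\frac sL-\frac s{2L}=\frac s{2L},\qquad
|\Re\xi_0(\tau)|+|\Im\xi_0(\tau)|\le Ls+\frac s{2L}\le2Ls .
\]
This proves (2).
\end{proof}

\section{A convexity property and a radial kernel}

The cone $S_L$ is stable under the real motions of the variable $\xi'$. We locate the values of $\Phi$ on the orbits of this group.

\begin{theorem}\label{conv}
Let $\xi\in S_L\setminus\{0\}$. Then $\Phi(\xi)\ne0$ and
\[
|\arg\Phi(\xi)|\le\frac\pi2+\arctan L .
\]
In particular, no $\Phi_{ij}$ takes a value in $(-\infty,0]$ on $U$.
\end{theorem}
\begin{proof}
For real $\xi$ this is clear. Otherwise $\ell(\xi)>0$, and we may assume $\Re\xi_0>0$. Choose $w\in\C$ with $w^2=\Phi(\xi')$, so that
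\[
\Phi(\xi)=(\xi_0+iw)(\xi_0-iw).
\]
By Lemma \ref{plane} below, $|\Im w|\le|\Im\xi'|$. Hence both factors have real part at least $\ell(\xi)$. The mean of their imaginary parts is $\Im\xi_0$, which is at most $L\,\ell(\xi)$. So one factor has argument at most $\arctan L$, while the other has argument less than $\pi/2$. The lower bound follows in the same way.

The last assertion holds on $P\subseteq\bigcup_L\Gamma_L$, and therefore on $U$ by invariance.
\end{proof}

\begin{lemma}\label{plane}
Let $u,Y\in\R^{d-1}$ and $w^2=\Phi(u+iY)$. Then $\Im w\in[-|Y|,|Y|]$.
\end{lemma}
\begin{proof}
We have $2(\Im w)^2=|w^2|-\Re w^2\le(|u|^2+|Y|^2)-(|u|^2-|Y|^2)$.
\end{proof}

\begin{remark}
This elementary inequality is the flat case of the convexity theorem for $SO_e(1,n)$ in \cite[\S4]{KO}. The number $w$ is the complex polar coordinate of $u+iY$, and $[-|Y|,|Y|]$ is the convex hull of a Weyl group orbit. The region bounded by a hyperbola in \cite{KO} becomes a region bounded by a parabola.
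\end{remark}

As in \cite{KO}, the convexity property turns a bound in one variable into a bound for a continued radial function.

\begin{theorem}\label{kernel}
There is a $K_\C$-invariant entire function $H$ on $\C^d$ with $\int_EH=1$ such that an estimate
\[
|H(\xi)|\le Ce^{-c|\xi|}
\]
holds on each cone $S_L$ and on each set $\{|\Im\xi|\le r\}$. The constants depend on $L$ and on $r$, respectively.
\end{theorem}
\begin{proof}
We use Arakelian's theorem (cf.\ \cite{RR}). Let $X\subseteq\C$ be closed, and suppose that its complement in the Riemann sphere is connected, and locally connected at $\infty$. Then every function continuous on $X$ and holomorphic in its interior is a uniform limit on $X$ of entire functions.

Take for $X$ the complement of the half-strip $\{\Re z<-1,\ |\Im z|<1\}$. We obtain an entire function $\psi$ with $|\psi(z)-\sqrt{z+2}|<1$ on $X$, for the principal square root. A sector $|\arg z|\le\theta<\pi$ meets the half-strip in a bounded set. Hence on every such sector
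\begin{equation}\label{sector}
|e^{-\psi(z)}|\le Ce^{-c\sqrt{|z|}} .
\end{equation}
On $[0,\infty)$ we have $|\Im\psi|<1$, so $\Re e^{-\psi}>0$ there. Thus $\int_Ee^{-\psi\circ\Phi}\ne0$, and we let $H$ be the multiple of $e^{-\psi\circ\Phi}$ with integral $1$.

By Theorem \ref{conv}, $\Phi$ maps $S_L$ into one of these sectors. By the same theorem and compactness of the unit sphere, $|\Phi(\xi)|\ge c|\xi|^2$ on $S_L$. If $|\Im\xi|\le r$, then $\Phi(\xi)=|\xi|^2+O(1+|\xi|)$. In both cases the estimate follows from (\ref{sector}).
\end{proof}

\section{Applications to the envelope of holomorphy}

Put $H_\eps(\xi)=\eps^{-d}H(\xi/\eps)$ for $0<\eps\le1$. For a polynomially bounded measurable function $F$ on $E^k$ define
\begin{equation}\label{A}
A_\eps F(x)=\int_{E^k}F(a)\prod_{j=1}^kH_\eps(x_j-a_j)\,da\qquad(x\in(\C^d)^k).
\end{equation}
By Theorem \ref{kernel} this is an entire function. We have $A_\eps1=1$ on $E^k$, and hence everywhere.

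\begin{theorem}\label{sum}
Let $f\in\Oc(U)$ be tempered of order $m$, and put $F=D^mf$. Then $F$ is polynomially bounded on $E^k\cap U$, and $A_\eps F\to F$ in $\Oc(U)$ as $\eps\to0$.
\end{theorem}
\begin{proof}
{\it Step 1: growth.} There is $N$ such that for every $L$ and every compact $Q\subseteq K_\C$,
\begin{equation}\label{growth}
|F(gy)|\le C(1+|y|)^N\qquad(g\in Q,\ y\in\Gamma_L).
\end{equation}
Indeed, let $r$ be the length of the shortest chord of $y$. Write $gy=(gR^{-1})Ry$, with $R$ as in Proposition \ref{rot}. Since $QK$ is compact,
\[
|f(gy)|\le C(1+|y|)^m\min(1,r)^{-m}.
\]
On the other hand, $|D(gy)|=|D(y)|\le C\min(1,r)(1+|y|)^{k(k-1)}$. This gives (\ref{growth}).

The rest of the proof uses only that $F$ is holomorphic on $U$ and satisfies (\ref{growth}). These properties are shared by the constant $1$ and by $F\circ g$ for every $g\in K_\C$.

\smallskip
{\it Step 2: reduction to $P$.} As $H$ is radial, a change of variables gives
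\[
A_\eps(F\circ g)(x)=(A_\eps F)(gx)
\]
for $g\in K$. By (\ref{growth}), both sides are holomorphic in $g\in K_\C$. Since $K$ is a real form of the connected group $K_\C$, the identity holds for all $g\in K_\C$. The open sets $gP$ cover $U$. It therefore suffices to prove uniform convergence on each compact set $B\subseteq P$. Fix $L$ with $B\subseteq\Gamma_L$.

\smallskip
{\it Step 3: moving the contour.} Fix $\eps$ and $x\in B$, and take $\gamma$, $\iota_\tau$ and $V$ from Proposition \ref{graph}. We apply $\iota_\tau$ to configurations point by point. For $\tau\in V$ put
\[
I(\tau)=\int_{E^k}F(\iota_\tau a)\prod_{j=1}^kH_\eps(x_j-\iota_\tau a_j)\,\bigl(1+i\tau\dot\gamma_0(a_{j,0})\bigr)\,da .
\]
If the points $a_j$ are distinct, then $\iota_\tau a\in\Gamma_{4L^2}\subseteq U$ for all $\tau\in V$. So for almost every $a$ the integrand is holomorphic in $\tau$. The difference $\iota_\tau a-a$ is bounded uniformly in $a$ and $\tau$. By (\ref{growth}) and Theorem \ref{kernel}, the integrand is dominated by $Ce^{-c|a|}$. Hence $I$ is holomorphic on the connected set $V$.

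Let $\tau=-it$ with $t$ real and small. Then $\iota_\tau(a)=a+t\gamma(a_0)$ is a bi-Lipschitz bijection of $E$, with positive Jacobian $1+t\dot\gamma_0(a_0)$. The change of variables formula gives $I(\tau)=A_\eps F(x)$. Thus $I$ is constant, and $A_\eps F(x)=I(1)$.

The same argument applies to the constant function $1$. With $y=\iota_1a$ we obtain
\begin{equation}\label{diff}
A_\eps F(x)-F(x)=\int_{E^k}\bigl(F(y)-F(x)\bigr)\prod_{j=1}^kH_\eps(x_j-y_j)\,\bigl(1+i\dot\gamma_0(a_{j,0})\bigr)\,da .
\end{equation}

\smallskip
{\it Step 4: the estimate.} From now on the constants are independent of $x\in B$ and of $\eps$. Put $r=|a-\Re x|$. Since $x=\iota_1(\Re x)$, we have $r\le|y-x|\le(1+L)r$. It follows that
\[
|F(y)-F(x)|\le Cr(1+r)^N .
\]
For small $r$ this holds because the derivative of $F$ is bounded on a neighborhood of $B$. For the remaining $r$ it follows from (\ref{growth}).

Both $x_j$ and $y_j$ lie on $\iota_1(E)$, so $x_j-y_j\in S_{4L^2}$. Theorem \ref{kernel} now gives
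\[
\prod_j|H_\eps(x_j-y_j)|\le C\eps^{-n}e^{-cr/\eps}.
\]
The Jacobian factors are at most $1+L$ in modulus. Hence the right side of (\ref{diff}) is $O(\eps)$, uniformly on $B$.
\end{proof}

The polynomial hull of a compact set $B\subseteq\C^n$ consists of all $x$ such that $|p(x)|\le\sup_B|p|$ for every polynomial $p$. In the following theorem no growth or invariance is assumed of the functions in $\Oc(U)$.

\begin{theorem}\label{main}
Let $d\ge2$ and $k\ge2$.
\begin{enumerate}
\item The map $\pi$ is injective, so that $\Uh$ is a domain in $(\C^d)^k$.
\item The polynomials are dense in $\Oc(U)$ and in $\Oc(\Uh)$.
\item The polynomial hull of every compact subset of $\Uh$ lies in $\Uh$. Every point of $\Uh$ lies in the polynomial hull of a compact subset of $U$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\mathcal P$ be the closure of the polynomials in $\Oc(U)$. It is an algebra containing all entire functions. By Runge's theorem, $1/z$ is a locally uniform limit of polynomials on $\C\setminus(-\infty,0]$. So $1/D\in\mathcal P$ by Theorem \ref{conv}. By Theorem \ref{sum}, $\mathcal P$ then contains every tempered function. Together with Lemmas \ref{facts}(1) and \ref{L2} this shows:

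\smallskip
\noindent$(*)$ {\it If $f\in\Oc(\Uh)$ and $\int|f|^2e^{-\nu\rho}<\infty$ for some $\nu\in\mathbb N$, then $f$ is a limit in $\Oc(\Uh)$ of polynomials composed with $\pi$.}

\smallskip
(1) Suppose that $p\ne q$ and $\pi(p)=\pi(q)=z$. Choose a smooth function $\chi$ which equals $1$ near $p$ and has compact support in a neighborhood of $p$ on which $\pi$ is injective. Then $\chi=0$ near $q$, and the support of $\bar\partial\chi$ does not meet $\pi^{-1}(z)$.

Apply Lemma \ref{facts}(2) to $\omega=\bar\partial\chi$ and $\varphi=2n\log|\pi-z|$. The solution $u$ is holomorphic near $p$ and $q$. As $e^{-\varphi}$ is not integrable near these points, $u(p)=u(q)=0$. Thus $f=\chi-u$ is holomorphic on $\Uh$, with $f(p)=1$ and $f(q)=0$.

We have $e^{\varphi}(1+|\pi|^2)^2\le Ce^{(n+2)\rho}$, so $(*)$ applies to $f$. It follows that $f$ is constant on the fibers of $\pi$, a contradiction.

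\smallskip
(2) By (1), the sets $\{\rho\le b\}$ are compact. Let $f\in\Oc(\Uh)$, let $B\subseteq\Uh$ be compact, and choose $b>\max_B\rho$. Let $\chi$ be smooth, compactly supported and equal to $1$ on $\{\rho\le b+1\}$.

Apply Lemma \ref{facts}(2) to $\omega=f\bar\partial\chi$ and $\varphi_\nu=\nu\max(\rho-b,0)$. Since $\varphi_\nu\ge\nu$ on the support of $\omega$, the solutions satisfy
\[
\int|u_\nu|^2e^{-\varphi_\nu}(1+|\pi|^2)^{-2}\le Ce^{-\nu}.
\]
On $\{\rho<b\}$ the functions $u_\nu$ are holomorphic and tend to $0$ in $L^2$. Hence the holomorphic functions $f_\nu=\chi f-u_\nu$ tend to $f$ uniformly on $B$.

Because $e^{\varphi_\nu}(1+|\pi|^2)^2\le e^{(\nu+2)\rho}$, statement $(*)$ applies to each $f_\nu$. So $f$ is a uniform limit of polynomials on $B$. The assertion for $\Oc(U)$ follows by restriction.

\smallskip
(3) In a domain of holomorphy in which the polynomials are dense, the polynomial hull of a compact set equals its holomorphic hull \cite[Thm.\ 2.7.3]{H}. This gives the first assertion.

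For $x\in\Uh$, evaluation at $x$ is continuous on $\Oc(U)$ by Lemma \ref{facts}(1). So there are a compact set $B\subseteq U$ and a constant $C$ with $|p(x)|\le C\sup_B|p|$ for all polynomials $p$. Applying this to the powers of $p$ removes the constant.
\end{proof}

The usual continuity principle requires an analytic disc to be joined to a disc inside the domain by a family of discs with boundaries in the domain. For $\Uh$ no such family is needed.

\begin{corollary}\label{disc}
Let $\phi$ be a continuous map from the closed unit disc to $(\C^d)^k$, holomorphic in the interior. If $\phi$ maps the unit circle into $\Uh$, then it maps the whole disc into $\Uh$.
\end{corollary}
\begin{proof}
By the maximum principle, the image of the disc lies in the polynomial hull of the image of the circle.
\end{proof}

\section{Applications to Wightman functions}

Let $W\in\Oc(U)$ be a $k$-point function of scalar Wightman fields. It is $K_\C$-invariant. On each component of $P$ it is the Fourier--Laplace transform, in the difference variables, of a tempered distribution supported in a product of light cones. The standard bound for such transforms (cf.\ \cite[Thm.\ IX.16]{RS}) says that $W$ is tempered of some order $m$. Its restriction to Euclidean configurations is the Schwinger function $\mathcal S$.

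\begin{theorem}\label{wick}
The function $W$ has a single-valued holomorphic continuation to the domain $\Uh$. Locally uniformly on $\Uh$,
\[
W(x)=D(x)^{-m}\lim_{\eps\to0}\int_{E^k}\mathcal S(a)\,D(a)^m\prod_{j=1}^kH_\eps(x_j-a_j)\,da .
\]
\end{theorem}
\begin{proof}
Since $1/D$ continues to $\Uh$, the polynomial $D$ has no zeros there. Now combine Theorems \ref{sum} and \ref{main}(1) with Lemma \ref{facts}(1).
\end{proof}

Call a function on $U$ {\it invariant} if it is invariant under translations and under $O(d,\C)$. The $k$-point functions of Wick polynomials in free scalar fields are holomorphic wherever all $\Phi_{ij}$ avoid $(-\infty,0]$. Already for $k=3$ this set is larger than $\Uh$ (cf.\ \cite{KW}). Nevertheless these functions are dense among the invariant ones.

\begin{theorem}\label{inv}
\begin{enumerate}
\item If $x\in\Uh$ and $\Phi_{ij}(y)=\Phi_{ij}(x)$ for all $i<j$, then $y\in\Uh$.
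\item Every invariant $f\in\Oc(U)$ is a limit of polynomials in the $\Phi_{ij}$.
\item Every invariant $f\in\Oc(U)$ is a limit of $k$-point functions $\langle\phi_1(x_1)\cdots\phi_k(x_k)\rangle$, where the $\phi_i$ are Wick polynomials, with complex coefficients, in free massive scalar fields.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) By Theorem \ref{main}(3), $\Uh$ is stable under translations and under $O(d,\C)$. So we may work in the subspace $\{x_k=0\}$. There the $\Phi_{ij}$ generate the $O(d,\C)$-invariant polynomials, by Weyl's first fundamental theorem. Hence the orbit closures of $x$ and $y$ contain the same closed orbit.

By the Hilbert--Mumford criterion (cf.\ \cite{B}), there is an algebraic homomorphism $\lambda:\C^*\to K_\C$ such that $\lim_{t\to0}\lambda(t)x$ exists and lies in this closed orbit. Corollary \ref{disc}, applied to $t\mapsto\lambda(t)x$, shows that the limit lies in $\Uh$. As $\Uh$ is open, it meets the orbit of $y$. Therefore it contains $y$.

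(2) Approximate $f$ by polynomials, restrict them to $\{x_k=0\}$, and average over $O(d)$. The averages are polynomials in the $\Phi_{ij}$. They converge to $f$ on $U\cap\{x_k=0\}$, and hence on $U$ by translation invariance.

(3) The two-point function of the free field of mass $\mu>0$ is $w_\mu\circ\Phi$, where $w_\mu(z)=\mu^{d-2}w_1(\mu^2z)$. The function $w_1$ is holomorphic on $\C\setminus(-\infty,0]$ and positive on $(0,\infty)$. In every sector $|\arg z|\le\theta<\pi$ it is $O(|z|^{-d/2}e^{-c\sqrt{|z|}})$. For $s>d/2$ it follows that
\[
\int_0^\infty\mu^{2s-1}w_1(\mu^2z)\,d\mu=c_sz^{-s},\qquad c_s>0,
\]
with locally uniform convergence on the cut plane.

So a continuous linear functional which annihilates all $w_\mu$ annihilates $z^{-s}$ for $s>d/2$. By analyticity in $s$ it does so for all $s\in\C$. By the Hahn--Banach theorem, the closed span of the $w_\mu$ contains all polynomials in $z$. In view of (2), $f$ is then a limit of finite sums
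\[
\sum_\alpha c_\alpha\prod_{i<j}w_{\mu_{ij}^\alpha}(\Phi_{ij}).
\]
Let $\chi^\alpha_{ij}=\chi^\alpha_{ji}$ be independent free fields of masses $\mu^\alpha_{ij}$. By Wick's theorem, this sum is the $k$-point function of the fields $\phi_i=\sum_\alpha c_\alpha^{1/k}\prod_{j\ne i}\chi_{ij}^\alpha$.
\end{proof}

\section{An estimate for the width of the envelope}

Proposition \ref{rot} provides a neighborhood of the Euclidean configurations in $U$, with a constant that depends on $k$. In the envelope this dependence disappears.

\begin{prop}\label{width}
Let $x\in(\C^d)^k$ satisfy
\[
|\Im(x_i-x_j)|<\frac1{\sqrt2}\tan\Bigl(\frac\pi{4d}\Bigr)\,|\Re(x_i-x_j)|\qquad(i<j).
\]
Then $x\in\Uh$.
\end{prop}
\begin{proof}
Put $r=\cot(\pi/4d)$. Let $\lambda$ map the unit disc conformally onto the half-disc $\{|z|<r,\ \Im z>0\}$, with $\lambda(0)=i$. It extends to a homeomorphism of the closures. The semicircle has harmonic measure $\frac4\pi\arctan\frac1r=\frac1d$ at the point $i$. So $\lambda$ is real on the unit circle outside an open arc of length $2\pi/d$.

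Write $x=a+ib$ with $a,b\in E^k$. Define an analytic disc with center $x$ by
\[
x_{j,l}(\zeta)=a_{j,l}+\lambda(e^{2\pi il/d}\zeta)\,b_{j,l}\qquad(1\le j\le k,\ 0\le l\le d-1).
\]
Let $\xi$ be a chord of $x(\zeta)$, and let $\eta$ be the corresponding chord of $a$. The hypothesis gives $|\xi-\eta|<|\eta|/\sqrt2$. Hence $|\Im\xi|+|\Re\xi-\eta|<|\eta|$. This implies $|\Im\xi|<|\Re\xi|$, that is, $\Re\Phi(\xi)>0$.

For $|\zeta|=1$, at most one of the $d$ coordinates of the configuration $x(\zeta)$ is not real. Since $\Uh$ is stable under permutations of the coordinates, Lemma \ref{one} below gives $x(\zeta)\in\Uh$. Corollary \ref{disc} now shows that $x\in\Uh$.
\end{proof}

For configurations in Minkowski space the next lemma is Ruelle's theorem \cite{R1}.

\begin{lemma}\label{one}
Suppose that all $x_j'$ are real and that no $\Phi_{ij}(x)$ lies in $(-\infty,0]$. Then $x\in\Uh$.
\end{lemma}
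\begin{proof}
Choose $v_1,\dots,v_k\in\C$ such that the differences $v_i-v_j$, $i<j$, are non-zero and pairwise linearly independent over $\R$. Put $x_j(\zeta)=(x_{j,0}+v_j\zeta,\,x_j')$. For each chord $\xi$ of $x(\zeta)$, the equation $\Re\xi_0=0$ defines a real line in the $\zeta$-plane. No two of these lines are parallel.

Take a circle around $0$ which avoids their finitely many intersection points, and which is so small that the hypothesis on the $\Phi_{ij}$ holds on it. At a point of this circle, $\ell$ is positive on all chords with at most one exception. An exceptional chord has the form $(ib,u)$, with $b$ and $u$ real and $|b|<|u|$.

Rotate by a small angle $t\ne0$ in the real plane spanned by $(1,0)$ and $(0,u)$. On the exceptional chord $\ell$ becomes $(|u|-|b|)|\sin t|>0$, and on the others it stays positive. Hence the circle is mapped into $U$, and Corollary \ref{disc} applies.
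\end{proof}

\end{document}
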